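# Gowers's matrix discrepancy conjecture and an elementary proof of the Erdős discrepancy theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large real matrix with ones on the diagonal has a large sum over some product $P\times Q$ of homogeneous arithmetic progressions. This was conjectured by Gowers and left open by Tao, whose solution of the Erdős discrepancy problem gives the positive semidefinite case. We show that a counterexample would have to resemble a character of bounded modulus under every dilation, and that this forces large sums. The proof is finite and self-contained. In particular, it proves the Erdős discrepancy theorem without any result on the distribution of primes or on correlations of multiplicative functions.

## 1. Introduction

Write $[N]=\{1,\dots,N\}$. A *homogeneous arithmetic progression* (HAP) is a set $\{d,2d,\dots,md\}$. For a matrix $a$ and sets of indices $P,Q$, put
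$$a(P,Q)=\sum_{i\in P}\sum_{j\in Q}a(i,j).$$

### Previous results

Erdős asked whether every $\pm1$ sequence has unbounded sums along HAPs. Tao [T1] proved this, and proved the same for sequences of unit vectors in a Hilbert space. His proof uses a reduction to multiplicative functions from the Polymath5 project. It then applies his logarithmically averaged Elliott theorem [T2], which rests on the Matomäki–Radziwiłł theorem [MR] and the entropy decrement argument. McNamara [Mc] gave a quantitative version.

In his account of Polymath5, Gowers proposed a stronger statement.

> **Conjecture** ([G, Conjecture 3.12]). For every $C$ there is an $N$ such that, for every real $N\times N$ matrix $a$ with ones on the diagonal, there are HAPs $P,Q\subseteq[N]$ with $|a(P,Q)|\ge C$.

Tao's theorem gives the case where $a$ is positive semidefinite, that is, $a(i,j)=\langle x_i,x_j\rangle$. In the introduction of [T1] he records that he cannot resolve the conjecture, and suggests that a variant of his argument should handle matrices with all entries $\pm1$. To my knowledge these are the best previous results. The reduction to multiplicative functions uses Plancherel's theorem to produce a probability measure, and a general matrix has no such positivity.

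### New results

We prove the conjecture.

**Theorem 1.** *For every $C>0$ there is an $N$ with the following property. If $a$ is a real $N\times N$ matrix with $a(i,i)\ge1$ for all $i$, then there are HAPs $P,Q\subseteq[N]$ with $|a(P,Q)|\ge C$.*

By duality we obtain the representation of a diagonal matrix that was sought in Polymath5 (see [G]).

**Corollary 2.** *For every $\varepsilon>0$ there are finitely many HAPs $P_k,Q_k$ and real numbers $\lambda_k$, with $\sum_k|\lambda_k|\le\varepsilon$, such that $\sum_k\lambda_k\,1_{P_k}\otimes1_{Q_k}$ is a diagonal matrix with nonnegative entries and trace $1$.*

**Corollary 3.**

1. *Let $X$ be any normed space, and let $x_i\in X$ and $y_i\in X^*$ satisfy $y_i(x_i)=1$ for all $i\ge 1$. Then at least one of the sequences $(x_i)$, $(y_i)$ has unbounded sums along HAPs.*
2. *If $F:\mathbb Q_{>0}\to\mathbb R$ has $F(1)=1$, then the sums $\sum_{i\le m}\sum_{j\le n}F(ri/j)$ are unbounded as $m,n\ge1$ and $r\in\mathbb Q_{>0}$ vary.*

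### Method and credit

Granville and Soundararajan [GS] study character sums in two steps. Their Theorem 2.1 shows that extremal behaviour forces a character to *pretend* to be a character of small conductor. Their Theorem 2.2 uses Pólya's Fourier expansion of a partial sum to convert such pretence into a lower bound. Our argument has a similar outline, for objects that are not multiplicative. The two steps are Lemmas 5 and 6 below. Tao's proof has the same outline, and accumulating the lower bound over powers of a prime goes back to [BCC], Polymath5 and [T1].

The main new ingredient is Proposition 4, which replaces an arbitrary matrix of bounded discrepancy by a periodic one. Its proof uses the Chinese remainder theorem to move many progressions with distinct differences into homogeneous position at once. I take that device, and the use of tensor powers, from work on the arithmetic Kakeya problem; see Green and Ruzsa [GR, §§2 and 4].

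### Conventions

A *segment* is a set $\{kd,(k+1)d,\dots,md\}$ with $d\ge1$ and $1\le k\le m$. For an $N\times N$ matrix put
$$\|a\|=\max\{|a(P,Q)|:\ P,Q\subseteq[N]\text{ segments}\}.$$
A segment is the difference of two HAPs, one possibly empty. So $\|a\|$ is at most four times the corresponding maximum over HAPs, and Theorem 1 follows from this statement:

$(*)$ *For every positive integer $C$ there is an $N$ such that no real $N\times N$ matrix has both $\|a\|\le C$ and $a(i,i)\ge1$ for all $i$.*

Singletons are segments, so $|a(i,j)|\le\|a\|$. We write $e(x)=e^{2\pi ix}$. Two random variables are *$\delta$-close* if their laws have $\ell^1$ distance at most $\delta$. In that case the expectations of any function bounded by $C$ differ by at most $C\delta$.

## 2. The periodic model

Given positive integers $H\mid L$, call a polynomial
$$U(t)=s(u+ct)$$
an *admissible line* if $s$ is a positive divisor of $H$, $u$ and $c$ are integers, and $\gcd(c,L)=1$. We do not require that $c\mid u$.

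**Proposition 4.** *Let $C,H$ be positive integers. There are positive integers $N,L$, with $H\mid L$, such that the following holds. Let $a$ be a real $N\times N$ matrix with $\|a\|\le C$ and $a(i,i)\ge1$ for all $i$. Then there is a function $K:\mathbb Z^2\to\mathbb R$, periodic modulo $L$ in each variable, such that*
$$\Big|\sum_{t\in[\ell]}\sum_{t'\in[\ell']}K(U(t),V(t'))\Big|\le C+1,\tag{A}$$
$$\sum_{\substack{t,t'\in[\ell]\\ t\ne t'}}K(U(t),U(t'))\le C+1-\ell\tag{B}$$
*for all admissible lines $U,V$ and all $\ell,\ell'\in[H]$.*

We prove this in Section 4. First we deduce the theorem.

## 3. Proof of Theorem 1 from Proposition 4

Fix a positive integer $C$ and set
$$A=C+1,\qquad h=4A,\qquad q=(2h)!,\qquad J=(100Aq)^2,\qquad H=q^J.$$
Take $N,L$ from Proposition 4. Suppose that $(*)$ fails for this $N$, and let $K$ be the resulting function. For $s\mid H$ define the dilate $K_s(u,v)=K(su,sv)$, and expand it as
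$$K_s(u,v)=\sum_{\xi,\eta\in L^{-1}\mathbb Z/\mathbb Z}\widehat K_s(\xi,\eta)\,e(\xi u+\eta v).$$
In this section $u,v$ are uniform modulo $L$, and $c,c'$ are uniform among the units modulo $L$, all independently.

### Every dilate is pretentious

**Lemma 5.** *For every $s\mid H$,*
$$\sum_{j=0}^{q-1}\widehat K_s(j/q,-j/q)\ge\frac12 .$$

*Proof.* For an integer $b$ put
$$\kappa(b)=\mathbb E_{u,c}\,K_s(u,u+cb).$$
Two residues having the same gcd with $L$ differ by a unit factor. Hence $\kappa(b)$ depends only on $\gcd(b,L)$.

Let $b$ be a positive multiple of $q$. We claim that there is an integer $b'$ with
$$\gcd(b',L)=\gcd(b,L),\qquad \gcd(b'+j,L)=\gcd(j,L)\quad(0<|j|<h).\tag{1}$$
Choose $b'$ modulo each prime power $p^\nu$ exactly dividing $L$, as follows.

- If $p\mid b$, take $b'\equiv b\pmod{p^\nu}$. For $0<|j|<h$ we have $j^2\mid q\mid b$. So the $p$-adic valuation of $b$ exceeds that of $j$, and $b+j$ has the same valuation as $j$.
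- If $p\nmid b$, then $p>2h$. Take $b'\equiv h\pmod{p^\nu}$. Then $p$ divides none of $b'$, $j$ and $b'+j$.

This proves (1).

Now take $U(t)=s(u+ct)$, $V(t)=s(u+cb'+ct)$ and $\ell=\ell'=h$. Averaging (A) and (B) over $u,c$ gives
$$\sum_{t,t'\in[h]}\kappa(b'+t'-t)\ge-A,\qquad \sum_{\substack{t,t'\in[h]\\t\ne t'}}\kappa(t'-t)\le A-h.$$
By (1), the terms with $t\ne t'$ in the two sums agree, and each term with $t=t'$ in the first sum equals $\kappa(b)$. Subtracting gives $h\kappa(b)\ge h-2A$, so $\kappa(b)\ge\frac12$.

Finally, average over $b\in q\mathbb Z/L\mathbb Z$. For each $c$, the product $cb$ is uniform on this subgroup. By orthogonality, the average of $\kappa(b)$ is the sum in the statement. ∎

The point is that $q$ depends only on $C$, and not on $s$ or $H$. Although we do not need this form, the lemma does say that $K_s$ correlates with a Dirichlet character of bounded modulus. Indeed its left side is $q\,\mathbb E_{u,v}K_s(u,v)1_{u\equiv v\ (q)}$, and
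$$1_{u\equiv v\ (q)}=\sum_{d\mid q}\frac1{\varphi(q/d)}\sum_{\chi\bmod q/d}\overline{\chi(u/d)}\,\chi(v/d),$$
where characters vanish at non-integers.

### The cost of pretence

Let $\Omega$ be the set of nonzero elements of $H^{-1}\mathbb Z/\mathbb Z$, and let $\operatorname{ord}\xi$ denote the order of $\xi$ in $\mathbb Q/\mathbb Z$.

**Lemma 6.** *For every $s\mid H$ we have $|\widehat K_s(0,0)|\le A/H^2$ and*
$$\sum_{\xi,\eta\in\Omega}(\operatorname{ord}\xi)(\operatorname{ord}\eta)\,|\widehat K_s(\xi,\eta)|^2\le400A^2 .$$

*Proof.* Put $S_\ell(\xi)=\sum_{t\in[\ell]}e(t\xi)$. By (A), the function
$$(u,v)\mapsto\sum_{t\in[\ell]}\sum_{t'\in[\ell']}K_s(u+ct,\,v+c't')$$
is bounded by $A$ in absolute value. Parseval's identity gives
$$\sum_{\xi,\eta}|\widehat K_s(\xi,\eta)|^2\,|S_\ell(c\xi)|^2\,|S_{\ell'}(c'\eta)|^2\le A^2.\tag{2}$$
The term $\xi=\eta=0$, with $\ell=\ell'=H$, gives the first assertion.

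For $\xi\in\Omega$ we have
$$\mathbb E_{\ell\in[H]}|S_\ell(\xi)|^2=\mathbb E_{\ell\in[H]}\frac{1-\cos2\pi\ell\xi}{2\sin^2\pi\xi}=\frac1{2\sin^2\pi\xi}.$$
If $\xi$ has order $r$, then $c\xi=1/r$ with probability $1/\varphi(r)\ge1/r$. Therefore
$$\mathbb E_{c,\ell}|S_\ell(c\xi)|^2\ge\frac1r\cdot\frac{r^2}{2\pi^2}\ge\frac r{20}.$$
Average (2) over independent $c,c',\ell,\ell'$ and keep only the terms with $\xi,\eta\in\Omega$. ∎

### The contradiction

Let $s=\prod_{p\mid q}p^{k_p}$, where the exponents $k_p$ are independent and uniform in $\{0,\dots,J-1\}$. Then $s\mid H$.

Fix a nonzero $\xi_0\in q^{-1}\mathbb Z/\mathbb Z$. Let $r$ be its order, and choose a prime $p\mid r$. Condition on all exponents except $k=k_p$, and write $s=s_0p^k$. Since $K_s(u,v)=K_{s_0}(p^ku,p^kv)$,
$$\widehat K_{s_0p^k}(\xi_0,-\xi_0)=\sum_{p^k\xi=\xi_0}\ \sum_{p^k\eta=-\xi_0}\widehat K_{s_0}(\xi,\eta).$$
Because $p\mid r$, every solution of $p^k\xi=\pm\xi_0$ has order exactly $rp^k$, which divides $H$. The sum has $p^{2k}$ terms, so Cauchy–Schwarz gives
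$$|\widehat K_{s_0p^k}(\xi_0,-\xi_0)|^2\le\sum_{\operatorname{ord}\xi=\operatorname{ord}\eta=rp^k}(rp^k)^2\,|\widehat K_{s_0}(\xi,\eta)|^2 .$$
Different values of $k$ involve disjoint sets of frequencies. By Lemma 6, the right sides sum over $0\le k<J$ to at most $400A^2$. Applying Cauchy–Schwarz in $k$ and then averaging over $s_0$, we obtain
$$\mathbb E_s|\widehat K_s(\xi_0,-\xi_0)|\le\frac{20A}{\sqrt J}.$$
Now average Lemma 5 over $s$:
$$\frac12\le\frac A{H^2}+\frac{20Aq}{\sqrt J}\le\frac1{16}+\frac15 .$$
This is false. So $(*)$ holds, and Theorem 1 follows. ∎

## 4. Proof of Proposition 4

We shall define $K(u,v)$ as an average of entries of $a$. Inequality (B) will come from pairs of points on one segment, and (A) from pairs of points on two segments. The difficulty is to make these two kinds of pairs have nearly the same distribution.

A point on one line and a point on another always lie on a third line, the one joining them. We build a finite family of lines in which each such joining line is distributed almost like a typical member of the family with the same residues. Steps 1–4 construct this family and do not involve $a$.

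Put $\delta=1/(2CH^2)$.

### Step 1. Frames

There is a finite set $\mathcal F$ of integer pairs $(\theta,\lambda)$ with $\lambda\ne0$, called *frames*, such that for a uniformly random frame
$$(\theta+\lambda i,\ \theta+\lambda j)\ \text{ is $\delta$-close to }\ (\theta,\ \theta+\lambda)\qquad\text{for all distinct }i,j\in[2H].\tag{3}$$

To see this, let $\lambda$ be uniform on the set of numbers $\pm\prod_{p\le2H}p^{\nu_p}$ with $0\le\nu_p<T$. For $T$ large, $(j-i)\lambda$ is $\delta/2$-close to $\lambda$ for all the relevant $i,j$. Next let $\theta$ be independent of $\lambda$ and uniform on an interval of integers. Take this interval so long that $\theta+\lambda i$ is $\delta/2$-close to $\theta$ for every fixed $\lambda$ and $i$. Then $(\theta+\lambda i,(j-i)\lambda)$ is $\delta$-close to $(\theta,\lambda)$, which gives (3).

Define
$$X=\{\theta+\lambda i:(\theta,\lambda)\in\mathcal F,\ 0\le i\le2H\},\qquad w=2H\max_{\mathcal F}|\lambda|,$$
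$$\Delta=w!,\qquad M=\Delta^2,\qquad L=\Delta^3.$$
Then $H\mid\Delta$, and the primes dividing $L$ are exactly those up to $w$. For $s\mid H$, each of these primes divides $L/s$. Hence admissibility of a line depends only on its coefficients modulo $L$.

Let $\mathcal M$ be the additive group of affine maps $x\mapsto\alpha x+\beta$ with $\alpha,\beta\in\Delta^{-1}\mathbb Z$. Let $G$ be its quotient by the subgroup of maps with $\alpha,\beta\in M\mathbb Z$. We call the image $\langle\psi\rangle\in G$ of $\psi\in\mathcal M$ its *class*. The group $G$ is finite and is annihilated by $L$.

For integers $x,y,u,v$ with $0<|x-y|\le w$, let $I_{x,y}^{u,v}$ be the affine map sending $x$ to $u$ and $y$ to $v$. Since $x-y$ divides $\Delta$, this map lies in $\mathcal M$. For fixed $x,y$, its class depends only on $u,v$ modulo $L$.

### Step 2. An alphabet of affine maps

A *test* consists of a frame $(\theta,\lambda)$ and an ordered pair of admissible lines, the lines being taken modulo $L$. There are finitely many tests. For each test we will choose representatives
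$$U(t)=u_0+u_1t,\qquad V(t)=v_0+v_1t$$
of its two lines. Put
$$x_t=\theta+\lambda t,\qquad y_t=\theta+\lambda(H+t).$$
To the test we attach the following $H^2+2$ elements of $\mathcal M$:
$$\rho(x)=U\Big(\frac{x-x_0}\lambda\Big),\qquad \rho'(x)=V\Big(\frac{x-y_0}\lambda\Big),\qquad \tau_{t,t'}=I_{x_t,\,y_{t'}}^{U(t),\,V(t')}\quad(t,t'\in[H]).$$
The maps $\tau_{t,t'}$ are the joining lines. They satisfy
$$\tau_{t,t'}(x_t)=\rho(x_t),\qquad\tau_{t,t'}(y_{t'})=\rho'(y_{t'}).\tag{4}$$

The slopes of $\rho$, $\rho'$ and $\tau_{t,t'}$ are
$$\frac{u_1}\lambda,\qquad\frac{v_1}\lambda,\qquad\frac{v_0+v_1t'-u_0-u_1t}{\lambda(H+t'-t)}.$$
These are distinct nonzero linear forms in $(u_0,u_1,v_0,v_1)$. Indeed, only the last kind involves $v_0$. In it, the coefficient of $v_0$ determines $t'-t$, and the coefficient of $v_1$ then determines $t'$.

Different tests have separate variables, and each variable is restricted only modulo $L$. Finitely many hyperplanes cannot cover a coset of a full-rank lattice. So we may choose the representatives in such a way that all the attached maps, over all tests, have distinct slopes.

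Each class in $G$ contains maps with infinitely many different slopes. By adding further maps we therefore obtain a finite *alphabet* $\mathcal A\subset\mathcal M$ such that:

- $\mathcal A$ contains every map attached to a test;
- distinct letters of $\mathcal A$ have distinct slopes;
- every class in $G$ contains the same number of letters.

### Step 3. Words, and their placement in the integers

Fix $n\ge2$ with $|G|\sqrt{|\mathcal A|/n}\le\delta$. For a *word* $\sigma=(\sigma_1,\dots,\sigma_n)\in\mathcal A^n$ put
$$m_\sigma=\Delta\sum_{k=1}^nB^k\operatorname{slope}(\sigma_k)\in\mathbb Z .$$
Here $B\equiv1\pmod L$ is chosen so large that the integers $m_\sigma$ are distinct. This is possible because $m_\sigma-m_{\sigma'}$ is a nonzero polynomial in $B$ when $\sigma\ne\sigma'$.

Choose an integer $W>\Delta$ with $W\equiv1\pmod L$ that is divisible by every prime $p>w$ dividing some difference $m_\sigma-m_{\sigma'}$ with $\sigma\ne\sigma'$. Define integers $D_\sigma,E_\sigma$ by
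$$x+W\sum_{k=1}^nB^k\sigma_k(x)=\frac{D_\sigma x+E_\sigma}\Delta .$$
Thus $D_\sigma=\Delta+Wm_\sigma$, which is nonzero because $W>\Delta$. Let $R_\sigma$ be the largest positive divisor of $D_\sigma$ that is coprime to $L$.

The numbers $R_\sigma$ are pairwise coprime. For suppose that a prime $p>w$ divides $D_\sigma$ and $D_{\sigma'}$, where $\sigma\ne\sigma'$. Then $p\mid W(m_\sigma-m_{\sigma'})$, so $p\mid W$ by the choice of $W$. Hence $p\mid\Delta$, which is impossible.

By the Chinese remainder theorem there are arbitrarily large integers $\omega$ with
$$M\mid\omega,\qquad R_\sigma\mid\Delta\omega+E_\sigma\quad\text{for every word }\sigma.\tag{5}$$
Define
$$\Psi_\sigma(x)=\omega+x+W\sum_{k=1}^nB^k\sigma_k(x).\tag{6}$$
Fix $\omega$, and then $N$, so large that $1\le\Psi_\sigma(x)\le N$ for all words $\sigma$ and all $x\in X$. These $N$ and $L$ depend only on $C$ and $H$.

Since $M\mid\omega$ and $WB^k\equiv1\pmod L$,
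$$\langle\Psi_\sigma\rangle=\langle\mathrm{id}\rangle+\sum_{k=1}^n\langle\sigma_k\rangle.\tag{7}$$

**Lemma 7.** *Let $(\theta,\lambda)$ be a frame, let $z\in\{\theta,\theta+\lambda H\}$, and let $U$ be an admissible line. Suppose that $\Psi_\sigma$ has the same class as the map $x\mapsto U((x-z)/\lambda)$. Then for each $\ell\in[H]$, the numbers $\Psi_\sigma(z+\lambda t)$ with $t\in[\ell]$ are distinct integers forming a segment in $[N]$.*

*Proof.* Write $U(t)=s(u+ct)$ as in the definition of admissibility. Equality of classes gives
$$\Psi_\sigma(z+\lambda t)=b+dt,$$
where $b,d$ are integers with $b\equiv su$ and $d\equiv sc\pmod M$. Hence $s\mid b$, and $d=sd'$ with $d'\equiv c\pmod\Delta$. In particular $d'$ is coprime to $L$, and so it is nonzero.

Comparing slopes gives $\Delta sd'=\lambda D_\sigma$. All prime factors of $\Delta$, $s$ and $\lambda$ are at most $w$, so $|d'|=R_\sigma$. By (5),
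$$\Delta b=\Delta\omega+E_\sigma+D_\sigma z\equiv0\pmod{R_\sigma},$$
so $R_\sigma\mid b$. Since $s$ and $R_\sigma$ are coprime, $d\mid b$. The numbers $b+dt$ are therefore consecutive multiples of $|d|$. They lie in $[N]$ because $z+\lambda t\in X$. ∎

### Step 4. Inserting one letter

For $\gamma\in G$, let $\mu_\gamma$ be the uniform distribution on the words with $\langle\Psi_\sigma\rangle=\gamma$. The class of a uniformly random letter is uniform in $G$. So by (7) there are exactly $|\mathcal A|^n/|G|$ such words.

Choose a random *template* as follows. Pick a position $k\in[n]$ uniformly. Then pick the letters $(\sigma_j)_{j\ne k}$ uniformly, subject to
$$\langle\mathrm{id}\rangle+\sum_{j\ne k}\langle\sigma_j\rangle=0 .$$
For a letter $\tau$, let $\sigma^\tau$ be the word obtained by placing $\tau$ in position $k$. By (7), $\Psi_{\sigma^\tau}$ has class $\langle\tau\rangle$.

**Lemma 8.** *For each $\tau\in\mathcal A$, the word $\sigma^\tau$ is $\delta$-close to a word with law $\mu_{\langle\tau\rangle}$.*

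*Proof.* Let $n_\tau(\sigma)$ be the number of occurrences of $\tau$ in $\sigma$. If $\langle\Psi_\sigma\rangle=\langle\tau\rangle$, then
$$\mathbb P(\sigma^\tau=\sigma)=\frac{n_\tau(\sigma)}n\cdot\frac{|G|}{|\mathcal A|^{n-1}}=\frac{|\mathcal A|\,n_\tau(\sigma)}n\,\mu_{\langle\tau\rangle}(\sigma).$$
The measure $\mu_{\langle\tau\rangle}$ is at most $|G|$ times the uniform measure on $\mathcal A^n$. Under the uniform measure, $n_\tau$ is binomial with parameters $n$ and $1/|\mathcal A|$. So the $\ell^1$ distance in question is at most
$$|G|\ \mathbb E_{\sigma\in\mathcal A^n}\Big|\frac{|\mathcal A|\,n_\tau(\sigma)}n-1\Big|\le|G|\sqrt{\frac{|\mathcal A|}n}\le\delta.\qquad∎$$

### Step 5. Definition of $K$

Now let $a$ be as in Proposition 4. For $x,y\in X$ with $0<|x-y|\le w$, and integers $u,v$, define
$$K_{x,y}(u,v)=\mathbb E_{\sigma\sim\mu_\gamma}\,a\big(\Psi_\sigma(x),\Psi_\sigma(y)\big),\qquad\text{where }\gamma=\langle I_{x,y}^{u,v}\rangle .$$
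For the words in this average, $\Psi_\sigma(x)\in u+M\mathbb Z$ and $\Psi_\sigma(y)\in v+M\mathbb Z$. Both are therefore integers in $[N]$, so the definition makes sense. The function $K_{x,y}$ is periodic modulo $L$ in each variable, and $|K_{x,y}|\le C$. Put
$$K(u,v)=\mathbb E_{(\theta,\lambda)\in\mathcal F}\,K_{\theta,\theta+\lambda}(u,v).$$
By (3), for all integers $u,v$ and all distinct $i,j\in[2H]$,
$$\Big|\mathbb E_{(\theta,\lambda)\in\mathcal F}\,K_{\theta+\lambda i,\,\theta+\lambda j}(u,v)-K(u,v)\Big|\le C\delta.\tag{8}$$

### Step 6. Proof of (B)

Fix an admissible line $U$ and a frame, and put $x_t=\theta+\lambda t$. Let $\psi(x)=U((x-\theta)/\lambda)$, and draw $\sigma$ from $\mu_{\langle\psi\rangle}$. By Lemma 7,
$$\sum_{t,t'\in[\ell]}a\big(\Psi_\sigma(x_t),\Psi_\sigma(x_{t'})\big)\le C .$$
The terms with $t=t'$ contribute at least $\ell$. For $t\ne t'$ we have $I_{x_t,x_{t'}}^{U(t),U(t')}=\psi$. Taking expectations therefore gives
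$$\sum_{\substack{t,t'\in[\ell]\\ t\ne t'}}K_{x_t,x_{t'}}(U(t),U(t'))\le C-\ell .$$
Average over the frame and apply (8) to each term. The total error is at most $H^2C\delta=\frac12$, which proves (B).

### Step 7. Proof of (A)

Fix admissible lines $U,V$ and a frame. These determine a test, and we use the notation $x_t,y_t,\rho,\rho',\tau_{t,t'}$ of Step 2 for it. By periodicity, replacing $U,V$ by the representatives chosen there changes none of the values $K_{x_t,y_{t'}}(U(t),V(t'))$.

Draw one random template and use it for all of these letters. The maps $\Psi_{\sigma^\rho}$ and $\Psi_{\sigma^{\rho'}}$ have classes $\langle\rho\rangle$ and $\langle\rho'\rangle$. Apply Lemma 7 to them with $z=x_0$ and $z=y_0$ respectively. For every template we obtain
$$\Big|\sum_{t\in[\ell]}\sum_{t'\in[\ell']}a\big(\Psi_{\sigma^\rho}(x_t),\ \Psi_{\sigma^{\rho'}}(y_{t'})\big)\Big|\le C.\tag{9}$$

Fix $t,t'$ and write $\tau=\tau_{t,t'}$. The words $\sigma^\rho$, $\sigma^{\rho'}$ and $\sigma^\tau$ agree outside position $k$. So (4) and (6) give the exact identity
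$$\big(\Psi_{\sigma^\rho}(x_t),\ \Psi_{\sigma^{\rho'}}(y_{t'})\big)=\big(\Psi_{\sigma^\tau}(x_t),\ \Psi_{\sigma^\tau}(y_{t'})\big).$$
By Lemma 8 and the definition of $\tau$, the expectation of the $(t,t')$ term in (9) is within $C\delta$ of $K_{x_t,y_{t'}}(U(t),V(t'))$. Hence
$$\Big|\sum_{t\in[\ell]}\sum_{t'\in[\ell']}K_{x_t,y_{t'}}(U(t),V(t'))\Big|\le C+H^2C\delta .$$
Average over the frame, and apply (8) with $i=t$ and $j=H+t'$. These indices are always distinct. We obtain (A) with the bound $C+2H^2C\delta=C+1$. This completes the proof of Proposition 4. ∎

## 5. The corollaries

*Proof of Corollary 2.* This is the separation argument of [G]. Take $N$ from Theorem 1 with $C=1/\varepsilon$. Let $\mathcal D$ be the set of nonnegative diagonal $N\times N$ matrices of trace $1$. Let $\mathcal H$ be the convex hull of the matrices $\pm\varepsilon\,1_P\otimes1_Q$, where $P,Q\subseteq[N]$ are HAPs. Both sets are compact and convex, and $0\in\mathcal H$.

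If they were disjoint, there would be a matrix $a$ whose entrywise inner product is greater than $1$ with every element of $\mathcal D$ and less than $1$ with every element of $\mathcal H$. Then $a(i,i)>1$ for all $i$, while $|a(P,Q)|<1/\varepsilon$ for all HAPs $P,Q\subseteq[N]$. This contradicts Theorem 1. ∎

*Proof of Corollary 3.* For part 1, apply Theorem 1 to $a(i,j)=\operatorname{Re}y_j(x_i)$ and use
$$|a(P,Q)|\le\Big\|\sum_{i\in P}x_i\Big\|\,\Big\|\sum_{j\in Q}y_j\Big\|.$$
For part 2, apply it to $a(i,j)=F(i/j)$. The number $r$ is the ratio of the common differences of $P$ and $Q$. ∎

**Remark.** Taking $a(i,j)=f(i)f(j)$ with $f:\mathbb N\to\{\pm1\}$ gives the Erdős discrepancy theorem. Every choice above is effective, but the resulting $N$ is very large. No improvement is claimed to the known rate of growth for $\pm1$ sequences.
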